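\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\LA}{{\mathfrak a}}
\newcommand{\LE}{{\mathfrak e}}
\newcommand{\LN}{{\mathfrak n}}
\newcommand{\LQ}{{\mathfrak q}}
\newcommand{\LS}{{\mathfrak s}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Hd}{\operatorname{Hd}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Thm}[theorem]{Theorem}
\newtheorem{Lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-isometries and Einstein solvmanifolds]
{Quasi-isometries of solvable Lie groups and Einstein solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

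\subjclass[2020]{Primary 53C30; Secondary 20F65, 22E25, 53C24, 53C25}
\keywords{Quasi-isometry, Einstein solvmanifold, Heintze group,
nilpotent and solvable Lie group}

\begin{abstract}
In this paper, we study the large scale geometry of a class of solvable Lie groups
which contains the groups of Iwasawa-type and the purely real Heintze groups.
We show that a completely solvable Lie group which is quasi-isometric to
one of these groups is isomorphic to it.
Consequently, quasi-isometric homogeneous Einstein manifolds of negative scalar
curvature are isometric up to scaling, and the existence of a left-invariant
Einstein metric of negative scalar curvature
is a quasi-isometry invariant of completely solvable Lie groups.
We also classify the simply-connected homogeneous manifolds of
nonpositive curvature up to quasi-isometry.
\end{abstract}

\maketitle

\section{Introduction}

An \textit{Einstein solvmanifold} is a simply-connected solvable Lie group
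with a left-invariant Einstein metric.
The basic examples are the irreducible symmetric spaces of noncompact type.
Tamaru (\cite{T}) placed them in a much larger family, by attaching an
Einstein solvmanifold to each parabolic subalgebra of a semisimple Lie algebra
(see \cite{KP} for an extension).
In this family, both the rank and the degree of nilpotency are unbounded.
B\"ohm and Lafuente (\cite{BL1}, \cite{BL2}) proved that Einstein solvmanifolds
exhaust the homogeneous Einstein manifolds of negative scalar curvature.
By Heber (\cite{H}) and Lauret (\cite{L}), the group can then be chosen to be of
Iwasawa-type, and it determines the metric up to isometry and scaling.
One would like to know how much of the rigidity of symmetric spaces
survives in this class.
A fundamental instance, due to Mostow (\cite{M}) in rank one and to
Kleiner and Leeb (\cite{KL}, see also \cite{EF}) in higher rank,
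is that symmetric spaces of noncompact type are distinguished,
up to scaling of the factors, by their quasi-isometry classes.

\medskip

Our aim is to prove this rigidity for all homogeneous Einstein manifolds
of negative scalar curvature.
We work with the solvable Lie groups of \textit{generalized Iwasawa-type}
(Definition \ref{def:type}), for which Jordan blocks are allowed on the root spaces.
Our main theorem (Theorem \ref{thm:main}) states that
\textit{a simply-connected completely solvable Lie group which is quasi-isometric
to a group of generalized Iwasawa-type is isomorphic to it}.
Cornulier (\cite{C2}) has conjectured that quasi-isometric completely solvable
Lie groups are always isomorphic.
We thus prove his conjecture whenever one of the two groups belongs to our class.
Our class contains no non-abelian nilpotent group,
and we say nothing about that case of the conjecture.

\medskip

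The main theorem and its proof have the following consequences.

\medskip

Firstly, two homogeneous Einstein manifolds with the same negative Einstein constant
are isometric as soon as they are quasi-isometric.
Furthermore, whether a completely solvable Lie group carries a left-invariant
Einstein metric of negative scalar curvature depends only on its quasi-isometry class
(Theorem \ref{thm:einstein}).
No assumption on the rank or on the nilradical is needed.

\medskip

Secondly, we obtain the quasi-isometry classification of homogeneous manifolds
of negative curvature.
Each of them is quasi-isometric to a \textit{purely real Heintze group}
$N \rtimes_D \R$, where $D$ is a derivation with positive eigenvalues
(\cite{Hei}, \cite{C2}).
It has been conjectured that quasi-isometric purely real Heintze groups are isomorphic
(see \cite{C2}, \cite{KLN}), and this is the rank one case of our theorem.
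It was known for groups of Carnot type by Pansu (\cite{P2}) and
Carrasco Piaggio (\cite{CP}), for abelian $N$ by Xie (\cite{X}),
for Heisenberg groups $N$ by Carrasco Piaggio and Sequeira (\cite{CS}),
and in some low dimensional cases by Kivioja, Le Donne and Nicolussi Golo (\cite{KLN}).

\medskip

Thirdly, the classification extends to all simply-connected homogeneous manifolds
of nonpositive curvature (Theorem \ref{thm:hadamard}).
For irreducible non-symmetric spaces of higher rank, the closest earlier result
that we know is by Bourdon and R\'emy (\cite{BR}), who distinguished the members of
a family of five-dimensional groups by $L^p$-cohomology.

\medskip

Fourthly, nilpotent Lie groups with real dilations are isomorphic as soon as
they are bi-Lipschitz equivalent (Theorem \ref{thm:bilip}).
For Carnot groups, this follows from the differentiability theorem in \cite{P2}.
In general a bi-Lipschitz map can be nowhere differentiable,
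as is shown by $(x,y) \mapsto (x+u(y),y)$ on $\R^2$ with the weights $(1,2)$,
where $u$ is a Weierstrass function of H\"older exponent $1/2$.

\medskip

The last result is proved first, in Section \ref{sec:nil}.
We differentiate in only one direction at a time, move this direction into the center,
and remove the non-differentiable part of the map by averaging.
In Sections \ref{sec:flat} and \ref{sec:construction},
we replace a given quasi-isometry by one which preserves
a distinguished family of flats.
This avoids a description of all quasi-isometries.
In Section \ref{sec:main}, the intersection pattern of these flats reduces
the main theorem to Section \ref{sec:nil}.

\medskip

Several of our tools are adapted from earlier work.
The blow-up and length-area arguments go back to \cite{P2},
and the passage from quasisymmetric to bi-Lipschitz equivalence is known
(\cite{P2}, \cite{CP}, \cite{LX}, see \cite{KLN}).
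Polynomial divergence of orbits is familiar from unipotent flows (\cite{R}),
and Dymarz and Xie (\cite{DX}) used a fixed point theorem to straighten shear maps.
Invariant measures on spaces of quasi-isometries were used by Shalom (\cite{Sh}).
Lemma \ref{lem:track} is an elementary relative of the multiplicative ergodic theorem
(cf.\ \cite{KM}), and Proposition \ref{prop:morse} follows a volume argument
of Mostow (\cite{M}, see also \cite{LS}).

\section{Preliminaries}
\label{sec:pre}

In this section, we fix the notation and introduce our class of groups.
Solvable Lie groups are assumed to be connected and simply-connected,
and are endowed with left-invariant Riemannian distances $d$.
We write $e^X = \exp X$, and denote by $\Hd$ the Hausdorff distance.
The letters $C$ and $c$ stand for positive constants which may change from line to line.
A quantity is $o(\|v\|)$ if, for every $\varepsilon>0$,
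its size is at most $\varepsilon \|v\| + C_\varepsilon$.

\medskip

A map $f$ between metric spaces is a \textit{quasi-isometric embedding} if
\[
C^{-1} d(x,y) - C \le d(f(x),f(y)) \le C d(x,y) + C ,
\]
and a \textit{quasi-isometry} if moreover its image is $C$-dense.
For a map $f$ between groups, we put
\[
c_f(x,y) := f(x)^{-1} f(xy), \qquad f \cdot s := c_f(s, \cdot\,) .
\]
This defines a right action on the maps with $f(e)=e$,
and one has $c_{f \cdot s}(x,y) = c_f(sx,y)$.

\medskip

A solvable Lie group $S$ is \textit{completely solvable} if $\ad_X$ has only real
eigenvalues for every $X \in \LS$.
A Cartan subalgebra $\LQ$ then gives a decomposition
$\LS = \LQ + \sum_{\alpha \in \Delta} \LS_\alpha$ into generalized weight spaces,
where the \textit{roots} $\alpha \in \Delta$ are nonzero real linear forms on $\LQ$.
The spaces $\LS_\alpha$ generate a nilpotent ideal $\LE$,
which is the last term of the lower central series of $\LS$.
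The corresponding subgroup $E$ is called the \textit{exponential radical}.
We call the projection $\hgt : S \to S/[S,S]$ onto a vector space the \textit{height}.

\begin{Thm}[\cite{G}, \cite{O}, \cite{C1}, \cite{HP}]
\label{thm:known}
Let $S$ be a completely solvable Lie group.
\begin{enumerate}
\item
For $Y \in \LE$, the ratio of $1 + d(e,e^Y)$ and $\log(2+\|Y\|)$
lies between two positive constants.
\item
The numbers $\dim S$ and $\dim S/E$ are quasi-isometry invariants.
\end{enumerate}
\end{Thm}

The two numbers in (2) are the asymptotic Assouad--Nagata dimension of $S$
and the dimension of its asymptotic cones, respectively.

\begin{Def}
\label{def:type}
Let $\LS = \LA + \LN$ be completely solvable and a semidirect sum of an abelian
subalgebra $\LA$ and a nilpotent ideal $\LN$.
Let $\LN = \sum_{\alpha \in \Delta} \LN_\alpha$ be the decomposition into
generalized weight spaces of $\LA$.
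The group $S = NA$ is said to be of \textit{generalized Iwasawa-type} if
\begin{enumerate}
\item[(I1)]
there is $H_0 \in \LA$ with $\alpha(H_0) > 0$ for every $\alpha \in \Delta$, and
\item[(I2)]
there are unipotent operators $U_\alpha$ such that
$\ad_H |_{\LN_\alpha} = \alpha(H) U_\alpha$ for every $H \in \LA$.
\end{enumerate}
It is of \textit{Iwasawa-type} if every $U_\alpha$ is the identity.
\end{Def}

The case $\dim \LA = 1$, $\LN \ne 0$ gives exactly the purely real Heintze groups.

Assume (I1), so that $N = E = [S,S]$.
We identify $A$ with $\LA$ and $N$ with $\LN$ by the exponential maps,
and choose the metric with $\LA \perp \LN$.
Then $\hgt : S \to \LA$ is $1$-Lipschitz, and the cosets $nA$ are isometrically
embedded Euclidean spaces. We call these cosets the \textit{flats} of $S$.
The function $m \mapsto d(e, mA)$ is continuous and proper on $N$, and
\begin{equation}
\label{eq:flatdist}
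d(na, nmA) = d(e, (a^{-1} m a) A) \qquad (n, m \in N, \ a \in A) .
\end{equation}
By taking $a = -tH_0$ with $t \to \infty$, one sees that
no flat lies in a bounded neighborhood of another one.

\begin{Def}
A \textit{dilation group} is a pair $(N,D)$ of a nilpotent Lie group $N$ and
a derivation $D$ of $\LN$ whose eigenvalues are real and positive.
The automorphisms $\delta_r := \exp((\log r) D)$, $r>0$,
are called the \textit{dilations}.
\end{Def}

Let $(N,D)$ be a dilation group, and identify $N$ with $\LN$ again.
The multiplication is then polynomial, and continuous homomorphisms are linear.
Denote by $V_\lambda$ the generalized eigenspaces of $D$, and put
$\LN_{\ge \lambda} := \sum_{\nu \ge \lambda} V_\nu$.
Take a Euclidean norm for which the $V_\lambda$ are orthogonal and
$D + D^\ast$ is positive definite.
The \textit{gauge} $|y|$ is defined by $\| \delta_{1/|y|} y \| = 1$ and $|e|=0$.
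It is continuous, proper, and smooth away from $e$, and satisfies
\[
|\delta_r y| = r |y|, \qquad |y^{-1}| = |y|, \qquad |yz| \le C(|y|+|z|) .
\]
Any continuous function which is positive away from $e$ and has the first property
is comparable to the gauge.
The $V_\lambda$-component of $y \neq e$ satisfies
\begin{equation}
\label{eq:gauge}
\| y_\lambda \| \le C |y|^\lambda \, (1 + |\log |y||)^{\dim N} .
\end{equation}
Put $B(x,r) := \{ xy \mid |y| \le r \}$.
The ball $B(e,r)$ is convex in $\LN$, and its Haar measure is
proportional to $r^{\tr D}$.
Hence the maximal inequality and the Lebesgue differentiation theorem hold
for these balls (\cite[Chapter I]{St}).
If $I$ is a connected normal subgroup invariant under the dilations,
then $N/I$ is a dilation group whose gauge is comparable to $\min_{i \in I} |yi|$.

\section{Nilpotent Lie groups with dilations}
\label{sec:nil}

In this section, we show that a dilation group is determined by its gauge
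up to bi-Lipschitz equivalence.
Let $(N,D)$ and $(N',D')$ be dilation groups.

\medskip

A map $f : N \to N'$ is \textit{Lipschitz} if $|c_f(x,y)| \le C|y|$,
and \textit{bi-Lipschitz} if it is bijective and both $f$ and $f^{-1}$ are Lipschitz.
A \textit{blow-up} of $f$ at $x_0$ is a locally uniform limit of the maps
\[
f^r(y) := \delta'_{1/r} \, c_f(x_0, \delta_r y)
\]
along a sequence $r \to 0$.
If $f$ is bi-Lipschitz, then every such sequence has a convergent subsequence
by the Arzel\`a--Ascoli theorem, and the blow-ups are bi-Lipschitz.
We say that $f$ is \textit{$(X,X')$-equivariant} if
$f(x e^{tX}) = f(x) e^{tX'}$ for all $x \in N$ and $t \in \R$.

\begin{Lem}
\label{lem:diff}
Let $f : N \to N'$ be continuous and injective, and let $DX = \lambda X \ne 0$.
Put $c_t(x) := c_f(x, e^{tX})$ and $u_t := t^{-1} |c_t|^\lambda$ for $t>0$.
Assume that $c_t$ takes values in $\LN'_{\ge \lambda}$, and that
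$u_t$ is bounded in $L^p_{\mathrm{loc}}$ as $t \to 0$ for some $p \in (1,\infty)$.
Then we have
\begin{enumerate}
\item
$t^{-1} c_t$ converges weakly in $L^p_{\mathrm{loc}}$ to a map
$\xi : N \to \ker (D' - \lambda)$, which is nonzero on a set of positive measure,
\item
every blow-up of $f$ at a Lebesgue point $x_0$ of $\xi$ is
$(X, \xi(x_0))$-equivariant.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $F$ and $v_t$ be the $V'_\lambda$-components of $f$ and $t^{-1} c_t$.
Since $c_t \in \LN'_{\ge \lambda}$, the Campbell--Hausdorff formula gives
$v_t(x) = t^{-1} (F(xe^{tX}) - F(x))$.
Since $c_t \to e$ locally uniformly, (\ref{eq:gauge}) gives
\begin{equation}
\label{eq:higher}
\| t^{-1} c_t - v_t \| \le \varepsilon_t u_t
\end{equation}
on each compact set, where $\varepsilon_t \to 0$.

Let $M$ be the nilpotent operator $D' - \lambda$ on $V'_\lambda$.
We claim that $M v_t = 0$.
The element $\delta'_{t^{-1/\lambda}} c_t$ has gauge $u_t^{1/\lambda}$,
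and its $V'_\lambda$-component is
$w_t := \exp(-\lambda^{-1} (\log t) M) v_t$.
By (\ref{eq:gauge}) and $p>1$, the maps $w_t$ are bounded in $L^1_{\mathrm{loc}}$.
Regard $X$ as a left-invariant vector field.
For a test function $\chi$, one has $\int \chi v_t = b + O(t)$ with
$b := - \int (X\chi) F$.
Hence $\exp(-\lambda^{-1} (\log t) M) b$ stays bounded as $t \to 0$.
It is a polynomial in $\log t$, and therefore $Mb = 0$.
Thus the continuous map $MF$ is constant along the flow of $X$,
which proves the claim.

The claim and the definition of the gauge yield $\|v_t\| \le u_t$.
Together with (\ref{eq:higher}), this shows that $t^{-1}c_t$ is bounded in
$L^p_{\mathrm{loc}}$ and converges weakly to $\xi := XF$,
which has values in $\ker M$.
Let $\psi$ be a smooth function on $N'$.
By expanding $\psi(f(x) c_t(x)) - \psi(f(x))$ to the first order
and dividing by $t$, we obtain
\begin{equation}
\label{eq:chain}
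X(\psi \circ f)(x) = (\xi(x) \psi)(f(x))
\end{equation}
in the sense of distributions.
If $\xi = 0$ almost everywhere, then $f$ is constant along the flow of $X$,
contrary to the injectivity. This proves (1).

Since $X$ and the values of $\xi$ are eigenvectors with the same eigenvalue,
$f^r$ satisfies (\ref{eq:chain}) with $\xi(x_0 \delta_r x)$ in place of $\xi(x)$.
These maps converge to $X' := \xi(x_0)$ in $L^1_{\mathrm{loc}}$.
Hence a blow-up $g$ satisfies $X(\psi \circ g) = (X'\psi) \circ g$.
The right-hand side is continuous, so that $t \mapsto g(xe^{tX})$ is
an integral curve of $X'$ for every $x$. This proves (2).
\end{proof}

Our next step moves the direction of equivariance into the center.

\begin{Lem}
\label{lem:center}
Let $f : N \to N'$ be bi-Lipschitz and $N \ne \{e\}$.
After finitely many blow-ups, $f$ becomes $(X,X')$-equivariant,
where $X$ and $X'$ are nonzero central eigenvectors of $D$ and $D'$.
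\end{Lem}

\begin{proof}
By a \textit{cone} we mean a closed subset of $\LN$ or $\LN'$
which is invariant under the dilations and under multiplication by real numbers.
For a cone $P \ne \{0\}$, let $\lambda(P)$ be the largest $\lambda$
with $P \subset \LN_{\ge \lambda}$.
Then $P$ contains an eigenvector $W \ne 0$ with eigenvalue $\lambda(P)$.
Indeed, take $Y \in P$ with nonzero $V_{\lambda(P)}$-component, and let $W$ be the
limit of $\delta_r Y / \| \delta_r Y \|$ as $r \to 0$.

We say that $f$ \textit{matches} cones $P$ and $P'$ if, for every $x$,
the bijection $c_f(x, \cdot\,)$ maps $P$ onto $P'$.
Assume that this holds with $P \ne \{0\}$.
If $\lambda(P) \le \lambda(P')$, then Lemma \ref{lem:diff} applies to $W$,
with bounded $u_t$.
The resulting map $\xi$ is nonzero and has values in
$\LN'_{\ge \lambda(P')} \cap \ker(D' - \lambda(P))$,
and hence $\lambda(P) = \lambda(P')$.
The same argument for $f^{-1}$ excludes $\lambda(P') < \lambda(P)$.
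We conclude that some blow-up of $f$ is $(W,W')$-equivariant
for nonzero eigenvectors with eigenvalue $\lambda(P)$.

Since $f$ matches $\LN$ and $\LN'$, we may assume that $f$ is $(X,X')$-equivariant
for nonzero eigenvectors with a common eigenvalue $\lambda$.
Define
\[
P(X) := \{ \lim_{k \to \infty} \Ad(e^{s_k X}) Y_k \mid s_k \in \R, \ Y_k \to 0 \} ,
\]
where only convergent sequences are considered.
This is a cone contained in $[X, \LN]$.
It is $\{0\}$ if $X$ is central.
Otherwise there is $Y$ with $\ad_X^l Y \ne 0 = \ad_X^{l+1} Y$ for some $l \ge 1$,
and $\Ad(e^{sX})(s^{-l} Y)$ has a nonzero limit as $s \to \infty$.
In this case $P(X) \ne \{0\}$ and $\lambda(P(X)) > \lambda$.
The equivariance gives
\[
c_f(x, e^{sX} y e^{-sX}) = e^{sX'} c_f(x e^{sX}, y) e^{-sX'} ,
\]
and $c_f(\cdot\,, y) \to e$ uniformly as $y \to e$.
Hence $c_f(x, \cdot\,)$ maps $P(X)$ into $P(X')$.
By applying this also to $f^{-1}$, we see that $f$ matches $P(X)$ and $P(X')$.
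Therefore, either $X$ and $X'$ are both central, or some blow-up of $f$ is equivariant
for eigenvectors with a larger eigenvalue.
The latter can happen only finitely many times.
\end{proof}

Let $I \subset N$ and $I' \subset N'$ be connected normal subgroups invariant
under the dilations, and $\varphi : I \to I'$ an isomorphism
commuting with the dilations.
We say that $\varphi$ is \textit{realized} by a bi-Lipschitz map $f : N \to N'$ if
$f(xi) = f(x) \varphi(i)$ for all $x \in N$ and $i \in I$.

\begin{Lem}
\label{lem:extend}
If $\varphi : I \to I'$ is realized and $I \ne N$, then $\varphi$ extends to
a realized isomorphism $J \to J'$ with $\dim J = \dim I + 1$.
\end{Lem}

\begin{proof}
Let $f$ realize $\varphi$.
It induces a bi-Lipschitz map $\bar f : N/I \to N'/I'$.
Every blow-up of $\bar f$ is induced by a blow-up of $f$,
which again realizes $\varphi$.
By Lemma \ref{lem:center}, we may assume that $f(e)=e$ and that $\bar f$ is
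$(X,X')$-equivariant for nonzero central eigenvectors.
Let $J$ and $J'$ be the preimages of $e^{\R X}$ and $e^{\R X'}$.
They are connected, normal, and invariant under the dilations.
Let $Z$ be the center of $I'$, which is a connected abelian normal subgroup of $N'$.

Our first claim is
\begin{equation}
\label{eq:congruent}
f \cdot j \equiv f \pmod Z \qquad \mbox{for every } j \in J .
\end{equation}
For $i \in I$, one has
\begin{equation}
\label{eq:poly}
c_f(xi, y) = \varphi(i)^{-1} \, c_f(x,y) \, \varphi(y^{-1} i y) .
\end{equation}
As a function of $i$, the left-hand side is bounded and the right-hand side is
polynomial. Hence both are equal to $c_f(x,y)$.
It follows that the conjugation by $c_f(x,y)$ on $I'$ does not depend on $x$.
For $j \in J$, the class of $c_f(x,j)$ modulo $I'$ does not depend on $x$ either.
Therefore its class $\psi(j)$ modulo $Z$ is independent of $x$,
and $\psi : J \to N'/Z$ is a continuous homomorphism.
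We now repeat the argument in $N'/Z$. There we have
$c_f(j,y) = \psi(j)^{-1} f(y) \psi(y^{-1} j y)$,
which is bounded and polynomial in $j$, and hence equal to $f(y)$.
This proves (\ref{eq:congruent}).

Next we average the maps $f \cdot j$.
Let $\mathcal A$ be the affine space of the maps $F = f \zeta$,
where $\zeta : N \to Z$ is continuous and $\zeta(e) = e$,
with the topology of locally uniform convergence.
When $Z$ is written additively,
\[
c_f(x,y)^{-1} c_F(x,y) = \zeta(xy) - \Ad(c_f(x,y)^{-1}) \zeta(x)
\]
is linear in $\zeta$.
By this and (\ref{eq:congruent}), $F \mapsto F \cdot j$ is a continuous
affine action of $J$ on $\mathcal A$.
For a suitable $C$, every $F$ in the orbit of $f$ satisfies
\[
| c_f(x,y)^{-1} c_F(x,y) | \le C |y| , \quad c_F(x,i) = \varphi(i)
\qquad (x, y \in N, \ i \in I) .
\]
These conditions define a compact convex set of Lipschitz maps,
since the balls $B(e,r)$ are convex.
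Hence the closed convex hull of the orbit is compact.
As $J$ is amenable, this hull contains a fixed point $F$, that is,
\begin{equation}
\label{eq:fixed}
F(jx) = F(j) F(x) \qquad (j \in J, \ x \in N) .
\end{equation}

Our second claim is that $F$ is bi-Lipschitz.
It induces $\bar f$ and satisfies $F(xi) = F(x)\varphi(i)$, so that it is bijective.
Put $r := |c_F(x,y)|$.
Since $\bar f$ is bi-Lipschitz, one can write $y = y_1 i$ with $|y_1| \le Cr$
and $i \in I$.
Then $\varphi(i) = c_F(x,y_1)^{-1} c_F(x,y)$ has gauge at most $Cr$.
Hence $|i| \le Cr$ and $|y| \le Cr$, as claimed.

Our last claim is that $\varphi_x := c_F(x, \cdot\,)|_J$ is independent of $x$
and commutes with the dilations.
By (\ref{eq:fixed}), $\varphi_e : J \to J'$ is a homomorphism and
\[
\varphi_x = \Ad(F(x)^{-1}) \circ \varphi_e \circ \Ad(x) .
\]
Since $F$ is Lipschitz, the linear maps $\exp(-tD') \circ \varphi_x \circ \exp(tD)$
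are bounded for $t \in \R$.
All eigenvalues are real, and hence these maps do not depend on $t$.
Thus $\varphi_x$ commutes with the dilations.
In particular, $\varphi_x - \varphi_e$ maps vectors of $V_\lambda$ into $V'_\lambda$.
By the above formula, it also maps them into $\sum_{\nu > \lambda} V'_\nu$.
This gives $\varphi_x = \varphi_e$.

Finally, $\varphi_e$ extends $\varphi$ and induces $e^{tX} \mapsto e^{tX'}$ on $J/I$.
It is therefore an isomorphism onto $J'$, and is realized by $F$.
\end{proof}

Every bi-Lipschitz map realizes the isomorphism of the trivial subgroups.
By applying Lemma \ref{lem:extend} repeatedly, we obtain the following.

\begin{Thm}
\label{thm:bilip}
If there is a bi-Lipschitz map from $(N,D)$ to $(N',D')$, then there is
a Lie algebra isomorphism $\varphi : \LN \to \LN'$ with
$\varphi \circ D = D' \circ \varphi$.
\end{Thm}

A homeomorphism $f : N \to N'$ is \textit{quasisymmetric} if there is an increasing
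homeomorphism $\eta$ of $[0,\infty)$ such that
\[
|c_f(x,y)| \le \eta(|y|/|z|) \, |c_f(x,z)| \qquad (x,y,z \in N, \ z \ne e) .
\]
This property passes to $f^{-1}$, and is kept when $D$ or $D'$ is multiplied by
a positive number.

\begin{Thm}
\label{thm:qs}
If there is a quasisymmetric map from $(N,D)$ to $(N',D')$, then there are
$\kappa>0$ and a Lie algebra isomorphism $\varphi : \LN \to \LN'$ with
$\varphi \circ D = \kappa D' \circ \varphi$.
\end{Thm}

\begin{proof}
Let $f$ be such a map. We may assume that $\dim N = \dim N' \ge 2$.
Rescale $D$ and $D'$ so that their smallest eigenvalues are $1$.
By symmetry, we may assume that $p := \tr D' \le \tr D$. Note that $p>1$.
Take $X$ with $DX = X$ and $|e^X| = 1$, and let $c_t$ and $u_t$ be as in
Lemma \ref{lem:diff} with $\lambda = 1$.
The quasisymmetry gives $B(f(x), |c_t(x)|) \subset f(B(x,Ct))$.
In terms of the measure $\nu(B) := \vol f(B)$, we thus have
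\[
u_t(x)^p \le C \, t^{-\tr D} \, \nu(B(x,Ct)) \qquad (0 < t \le 1) .
\]
By the Fubini theorem, $u_t$ is bounded in $L^p_{\mathrm{loc}}$,
and Lemma \ref{lem:diff} applies.
By the maximal inequality, $u_t(x)$ is bounded as $t \to 0$ for almost every $x$.
Choose such a point $x_0$ which is also a Lebesgue point of $\xi$ with
$X' := \xi(x_0) \ne 0$.

The maps $f^r$ are quasisymmetric with the same $\eta$, they fix $e$,
and $|f^r(e^X)| = u_r(x_0)$ is bounded.
Hence they are locally bounded, and they are equicontinuous,
as one sees by taking $xz \in \{ e, e^X \}$ in the definition.
Let $g$ be a blow-up. It is $(X,X')$-equivariant.
For $t = |y|$, the quantities $|c_g(x,y)|$ and $|c_g(x,e^{tX})| = t |e^{X'}|$
differ at most by the factor $\eta(1)$.
Thus $g$ is injective and proper, hence surjective by the invariance of domain,
and it is bi-Lipschitz.
Theorem \ref{thm:bilip} completes the proof.
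\end{proof}

\section{Quasi-flats}
\label{sec:flat}

In this section, $S = NA$ is of generalized Iwasawa-type and $r := \dim \LA$.
We show that an $r$-dimensional quasi-flat with asymptotically linear height
is uniformly close to a flat.

\begin{Lem}
\label{lem:track}
Let $q : \R^k \to S$ be Lipschitz, and assume that $\hgt(q(v)) = Lv + o(\|v\|)$
for a linear map $L : \R^k \to \LA$.
Then there is $n_0 \in N$ with $d(q(v), n_0 e^{Lv}) = o(\|v\|)$.
\end{Lem}

\begin{proof}
Write $q(v) = n(v) a(v) \in NA$, and let $n_\alpha(v)$ be the
$\LN_\alpha$-component of $n(v)$.
We call a function of $v$ \textit{$\alpha$-small} if its norm is at most
$\exp(\alpha(Lv) + o(\|v\|))$.
For $\|w - v\| \le 1$, the element $a(v)^{-1} n(v)^{-1} n(w) a(v)$ is bounded.
Hence the $\LN_\alpha$-component of $n(v)^{-1} n(w)$ is $\alpha$-small,
uniformly in $w$.

Order the roots so that $\alpha(H_0)$ is nondecreasing.
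We show inductively that $n_\alpha$ is $\alpha$-small,
after a left translation of $q$ by an element of $N$.
Assume this for the roots preceding $\alpha$.
The Campbell--Hausdorff formula then shows that $n_\alpha(w) - n_\alpha(v)$
is $\alpha$-small for $\|w-v\| \le 1$.
If $\alpha \circ L = 0$, it is enough to sum along the segment from $0$ to $v$.
Otherwise, take a unit vector $u$ with $\alpha(Lu) < 0$.
As $j \to \infty$, the sequence $n_\alpha(v + ju)$ converges to some
$Y \in \LN_\alpha$, which is independent of $v$.
By summing a geometric series, one sees that $n_\alpha(v) - Y$ is $\alpha$-small.
The left translation by $e^{-Y}$ subtracts $Y$ from $n_\alpha$ and does not change
the preceding components. This finishes the induction.

Now $e^{-Lv} n(v) e^{Lv}$ has norm at most $\exp(o(\|v\|))$,
and $a(v) - Lv = o(\|v\|)$.
The lemma follows from Theorem \ref{thm:known} (1).
\end{proof}

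\begin{Prop}
\label{prop:morse}
Let $q : \R^r \to S$ be a Lipschitz quasi-isometric embedding,
and assume that $\hgt(q(v)) = Lv + o(\|v\|)$ for a linear isomorphism $L$.
Then $\Hd(q(\R^r), n_0 A) \le R$ for some $n_0 \in N$,
where $R$ depends only on $S$ and on the Lipschitz and quasi-isometry constants of $q$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:track}, we may assume that $d(q(v), e^{Lv}) = o(\|v\|)$.
We use the gauge of $(N,D)$, where $D := \ad_{H_0}|_{\LN}$.
For $x = am \in AN$, define
\[
T(x) := \max \{ 0, \log |m| \}, \qquad \pi(x) := a + T(x) H_0 \in \LA .
\]
Since $x e^{T(x)H_0} = \pi(x) m_1$ with $|m_1| \le 1$, we have
\begin{equation}
\label{eq:retract}
d(x, \pi(x)) \le C(1 + T(x)) .
\end{equation}

We differentiate $T$ along left-invariant vector fields on the open set $\{ T>0 \}$.
For $Y \in \LN$, the homogeneity of the gauge shows that $(YT)(x)$ is the derivative
of $\log |\cdot|$ at $m_1$ in the direction $\exp(-T(x)D) Y$.
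Hence $|YT| \le C e^{-cT} \|Y\|$.
For $H \in \LA$, the derivative $HT$ is a function of $m$ invariant under
the dilations, and hence is bounded. One also has $H_0 T = -1$.
Thus $d\pi$ is bounded, $d\pi(H_0) = 0$, and $d\pi$ is $O(e^{-cT})$ on $\LN$.
It follows that $\pi$ is Lipschitz on $S$, and that
\[
|\det d(\pi \circ q)| \le C e^{-c \, T \circ q}
\quad \mbox{almost everywhere on } \{ T \circ q > 0 \} .
\]

Since $\pi$ is the identity on $A$, we have $\pi(q(v)) = Lv + o(\|v\|)$.
Hence $\pi \circ q$ is surjective, by degree theory.
Let $a \in A$ be at a large distance $\rho$ from $q(\R^r)$,
and let $B$ be the unit ball of $A$ around $a$. Put
\[
K_k := \{ v \mid \pi(q(v)) \in B, \ k \le T(q(v)) < k+1 \} \qquad (k = 0,1,\ldots) .
\]
By (\ref{eq:retract}), $K_k$ is empty for $k < c\rho$,
and has diameter at most $Ck$ otherwise.
The area formula yields
\[
\vol B \le C \sum_{k \ge c\rho} k^r e^{-ck} ,
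\]
which bounds $\rho$ from above.

Thus there is a map $\sigma : A \to \R^r$ with $d(q(\sigma(a)), a) \le C$.
It is a quasi-isometric embedding between Euclidean spaces of the same dimension.
Such a map has $C$-dense image, with $C$ depending only on its constants;
otherwise a rescaled limit would be a bi-Lipschitz embedding of $\R^r$ into itself
which is not surjective.
Hence $q(\R^r)$ also lies in a uniformly bounded neighborhood of $A$.
\end{proof}

\section{Construction of a quasi-isometry preserving flats}
\label{sec:construction}

In this section, we improve a given quasi-isometry by means of an invariant measure.
We need a lemma on the speed of paths.

\begin{Lem}
\label{lem:speed}
Let $\gamma : [0,\infty) \to S$ be a Lipschitz path in a completely solvable Lie group.
If $\hgt(\gamma(t)) = o(t)$, then $d(e, \gamma(t)) = o(t)$.
\end{Lem}

\begin{proof}
The asymptotic cone of the nilpotent group $S/E$ is a Carnot group
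with the same abelianization (\cite{P1}).
Any rescaled limit of the image of $\gamma$ is a Lipschitz curve in this Carnot group
with constant projection to the abelianization, and hence is constant.
Therefore $\gamma(t) = z(t) \sigma(t)$ with $z(t) \in E$ and $d(e,\sigma(t)) = o(t)$.
The element
\[
z(k)^{-1} z(k+1) = \sigma(k) \gamma(k)^{-1} \gamma(k+1) \sigma(k+1)^{-1}
\]
is at distance $o(k)$ from $e$.
By Theorem \ref{thm:known} (1), its logarithm has norm at most $\exp(o(k))$.
Since $E$ is nilpotent, the logarithm of $z(k)$ satisfies the same bound.
Hence $d(e,z(k)) = o(k)$.
\end{proof}

Let $S$ and $S'$ be quasi-isometric completely solvable Lie groups.
There is a Lipschitz quasi-isometry $f_0 : S \to S'$ with $f_0(e)=e$.
To obtain it, one restricts a quasi-isometry to the vertices of a triangulation
of bounded geometry and extends it over the skeleta,
using that $S'$ is homogeneous and diffeomorphic to a Euclidean space.
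Let $\Omega$ be the closure of the orbit $f_0 \cdot S$ in the topology of
locally uniform convergence.
It is a compact metrizable $S$-space,
and consists of Lipschitz quasi-isometries with uniform constants.
Since $S$ is amenable, there is an $S$-invariant probability measure $\mu$ on $\Omega$.

\begin{Lem}
\label{lem:ergodic}
Let $\LQ$ be a Cartan subalgebra of $\LS$, and assume that $[\LQ,\LQ] \subset \LE$.
For $\mu$-almost every $\omega$, there is a linear map $L_\omega : \LQ \to S'/[S',S']$,
depending measurably on $\omega$, such that
\[
\hgt(\omega(e^X)) = L_\omega X + o(\|X\|) \quad (X \in \LQ), \qquad
\ker L_\omega \subset [\LS,\LS] .
\]
\end{Lem}

\begin{proof}
Put $Q := \exp \LQ$ and $h(\omega,x) := \hgt(\omega(x))$.
The map $h$ is uniformly Lipschitz in $x$, and
$h(\omega,xy) = h(\omega,x) + h(\omega \cdot x, y)$.
Since $Q$ is nilpotent and $[Q,Q] \subset E$, Theorem \ref{thm:known} (1) gives
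\begin{equation}
\label{eq:log}
d(x e^{tX}, e^{tX}) = O(\log t), \qquad
d(e^{tX}, e^{tY}) \le Ct \|X-Y\| + O(\log t)
\end{equation}
as $t \to \infty$, for $x \in Q$ and $X,Y \in \LQ$ in bounded sets.

By the Birkhoff ergodic theorem, $t^{-1} h(\omega, e^{tX})$ converges almost everywhere
to the conditional expectation of $h(\cdot\,, e^X)$ with respect to
the $e^X$-invariant sets.
By the first estimate in (\ref{eq:log}), the limit is $Q$-invariant.
Hence it is also the conditional expectation with respect to the $Q$-invariant sets.
The latter expectation of $h(\cdot\,,x)$ is a continuous homomorphism from $Q$
to an $L^2$-space, so that the limit is linear in $X$.
Therefore, for almost every $\omega$, there is a linear map $L_\omega$ with
$t^{-1} h(\omega, e^{tX}) \to L_\omega X$ for all $X$ in a countable dense set.
By the second estimate in (\ref{eq:log}), the convergence is locally uniform on $\LQ$.

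If $L_\omega X = 0$, then Lemma \ref{lem:speed} gives $d(e, \omega(e^{tX})) = o(t)$.
Hence $d(e, e^{tX}) = o(t)$, which forces $X \in [\LS,\LS]$.
\end{proof}

From now on, we assume that $S' = N'A'$ is of generalized Iwasawa-type,
and put $r := \dim \LA'$. The group $S$ is still arbitrary.

\begin{Prop}
\label{prop:structure}
The Lie algebra $\LS$ is a semidirect sum $\LA + \LN$ of an abelian Cartan subalgebra
and a nilpotent ideal, and satisfies {\rm (I1)}.
One has $\dim \LA = r$ and $\dim \LN = \dim \LN'$.
\end{Prop}

\begin{proof}
Lemma \ref{lem:ergodic}, with the roles of $S$ and $S'$ exchanged,
gives an injective linear map $\LA' \to S/[S,S]$.
By Theorem \ref{thm:known} (2), we obtain
\[
r \le \dim S/[S,S] \le \dim S/E = r ,
\]
and hence $E = [S,S]$.
Thus Lemma \ref{lem:ergodic} applies to a Cartan subalgebra $\LQ$ of $\LS$.
Since $\LS = \LQ + \LE$, almost every $L_\omega : \LQ \to \LA'$ is surjective.
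Let $\LA'_+$ be the nonempty open cone on which all roots of $\LS'$ are positive.
Then
\[
\mathcal O := \{ X \in \LQ \mid \mu \{ \omega \mid L_\omega X \in \LA'_+ \} > 0 \}
\]
is a nonempty open set.

We claim that $\alpha(X) \ge 0$ for every $X \in \mathcal O$ and
every root $\alpha$ of $\LS$.
Suppose that $\alpha(X) < 0$.
Take $0 \ne Y \in \LS_\alpha$ with $[X,Y] = \alpha(X) Y$,
and put $x := e^{\varepsilon Y}$ for $\varepsilon > 0$.
By Theorem \ref{thm:known} (1), there is $c>0$, independent of $\varepsilon$
and $\omega$, such that
\begin{equation}
\label{eq:diverge}
\liminf_{t \to \infty} \, t^{-1} d(\omega(x e^{tX}), \omega(e^{tX})) \ge c .
\end{equation}
As $\varepsilon \to 0$, the function $\omega \mapsto L_{\omega \cdot x}$ converges to
$\omega \mapsto L_\omega$ in measure.
Hence we can choose $\varepsilon$ and $\omega$ so that $H := L_\omega X$ and
$\tilde H := L_{\omega \cdot x} X$ are defined, belong to $\LA'_+$,
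and satisfy $\|H - \tilde H\| < c$.
For $H \in \LA'_+$ and $s \in S'$, the distance $d(s e^{tH}, e^{tH})$ is bounded
for $t \ge 0$.
Therefore Lemma \ref{lem:track} shows that $\omega(e^{tX})$ and
$\omega(xe^{tX}) = \omega(x) \, (\omega \cdot x)(e^{tX})$
are within $o(t)$ of $e^{tH}$ and $e^{t \tilde H}$, respectively.
This contradicts (\ref{eq:diverge}), and proves the claim.

Since $\mathcal O$ is open, all roots are positive on $\mathcal O$.
Hence $\sum_\alpha \LS_\alpha$ is a subalgebra, and is equal to $\LE = [\LS,\LS]$.
Thus $\LA := \LQ$ is abelian of dimension $r$, and (I1) holds with $\LN := \LE$.
The last equality follows from $\dim S = \dim S'$.
\end{proof}

In particular, the flats of $S$ are now defined.

\begin{Prop}
\label{prop:flats}
There are a Lipschitz quasi-isometry $f : S \to S'$, a homeomorphism $g : N \to N'$
and $R>0$ such that $\Hd(f(nA), g(n)A') \le R$ for every $n \in N$.
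\end{Prop}

\begin{proof}
By Lemma \ref{lem:ergodic} and Proposition \ref{prop:structure},
almost every $L_\omega : \LA \to \LA'$ is an isomorphism.
By Proposition \ref{prop:morse}, there is $R$ such that
\[
\Omega_0 := \{ \omega \in \Omega \mid
\Hd(\omega(A), n'A') \le R \mbox{ for some } n' \in N' \}
\]
has full measure.
The elements $n'$ which occur here satisfy $d(e,n'A') \le R$,
and hence lie in a compact set.
It follows that $\Omega_0$ is closed, and so it contains the support of $\mu$.
Take $f$ in this support. Then $f \cdot n \in \Omega_0$ for every $n \in N$.
Thus $f(nA) = f(n) \, (f \cdot n)(A)$ is within Hausdorff distance $R$ of
a flat $g(n)A'$.

No flat lies in a bounded neighborhood of another one.
Hence $g(n)$ is unique, and $g$ is injective.
A sequence of flats meets a bounded set if and only if the corresponding sequence
in $N$ or $N'$ is bounded. Hence $g$ is locally bounded and proper.
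If $n_k \to n$ and $g(n_k) \to n'$, then $f(nA)$ lies in the closed $R$-neighborhood of
$n'A'$, so that $n' = g(n)$. Thus $g$ is continuous.
Since $\dim N = \dim N'$, the invariance of domain shows that $g$ is a homeomorphism.
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

In this section, we recover the Lie algebra $\LS$ from the way the flats
approach each other.
We keep $S$, $S'$, $f$ and $g$ as in Proposition \ref{prop:flats}, and define
\[
h_n : \LA \to \LA' : a \mapsto \hgt(f(na)) \qquad (n \in N) .
\]
One has $d(f(na), g(n) h_n(a)) \le 2R$.
Hence the maps $h_n$ are quasi-isometries with uniform constants.
They depend continuously on $n$.

\medskip

For a group of generalized Iwasawa-type, let $|\cdot|_\alpha$ be the gauge of
the abelian dilation group $(\LN_\alpha, U_\alpha)$.
For $m \in N$ with components $m_\alpha$, we consider the nonempty convex polyhedron
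\[
\Pi(m) := \{ a \in \LA \mid \alpha(a) \ge \log |m_\alpha|_\alpha
\mbox{ for all } \alpha \in \Delta \} .
\]
The $\LN_\alpha$-component of $a^{-1} m a$ has gauge
$e^{-\alpha(a)} |m_\alpha|_\alpha$.
By moving $a$ in the direction $H_0$, one sees that $\| a^{-1} m a \|$ and
$d(a, \Pi(m))$ are bounded in terms of each other.
At this moment $\Pi$ is defined only for $S'$.
The above remark and (\ref{eq:flatdist}) yield the following.

\begin{Lem}
\label{lem:key}
Let $n,m \in N$ and $a \in A$, and put $m' := c_g(n,m)$ and $a' := h_n(a)$.
Each of the quantities
\[
\| a^{-1} m a \|, \qquad \| a'^{-1} m' a' \|, \qquad d(a', \Pi(m'))
\]
is bounded above in terms of any other one, independently of $n$, $m$ and $a$.
\end{Lem}

First of all, we complete Proposition \ref{prop:structure}.

\begin{Lem}
\label{lem:I2}
The group $S$ is of generalized Iwasawa-type.
\end{Lem}

\begin{proof}
Let $Y \in \LN_\alpha$, and let $0 \ne Y_0 \in \LN_\alpha$ be a common eigenvector
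of $\ad_{\LA}$.
Put $\Pi_1 := \Pi(c_g(e,e^Y))$, $\Pi_0 := \Pi(c_g(e,e^{Y_0}))$ and
$\Sigma := \{ \alpha \ge 0 \} \subset \LA$.
Lemma \ref{lem:key} gives $\Hd(h_e(\Sigma), \Pi_0) < \infty$.
For $a \in \Sigma$, put $\tilde a := a + C \log(2+\|a\|) H_0$.
If $C$ is large, then $\exp(-\ad_{\tilde a}) Y$ is bounded on $\Sigma$.
By Lemma \ref{lem:key} again, every $b \in \Pi_0$ is within
$O(\log(2+\|b\|))$ of $\Pi_1$.

A linear form which is not bounded below on a polyhedron decreases linearly
along a ray in it.
Hence every root occurring in the inequalities for $\Pi_1$ is bounded below on $\Pi_0$,
and so $\Pi_0$ lies in a bounded neighborhood of $\Pi_1$.
Therefore $\exp(-\ad_a) Y$ is bounded on $\Sigma$.
It is polynomial on $\ker \alpha$, and thus $[\ker \alpha, Y] = 0$.
This means that $\ad_H|_{\LN_\alpha}$ depends only on $\alpha(H)$, which is (I2).
\end{proof}

Now $\Pi$ is defined for both groups, and Lemma \ref{lem:key} gives
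\begin{equation}
\label{eq:polyhedra}
\Hd \big( h_n(\Pi(m)), \, \Pi(c_g(n,m)) \big) \le C \qquad (n,m \in N) .
\end{equation}
Put $\Phi := \{ \alpha / \alpha(H_0) \mid \alpha \in \Delta \}$,
and define $\Phi'$ likewise.
Any two distinct elements of $\Phi$ are linearly independent.
The polyhedra $\Pi(m)$ are exactly the finite intersections of half-spaces
$\{ \beta \ge t \}$ with $\beta \in \Phi$, and $\Pi(m) = \LA$ only for $m = e$.
In what follows, the terms $O(1)$ are uniform in all variables.

\begin{Lem}
\label{lem:walls}
There are a bijection $\Phi \to \Phi' : \beta \mapsto \beta'$ and functions
$\tau_{n,\beta} : \R \to \R$ such that
\begin{enumerate}
\item
$\beta'(h_n(a)) = \tau_{n,\beta}(\beta(a)) + O(1)$,
\item
$C^{-1}(t-s) - C \le \tau_{n,\beta}(t) - \tau_{n,\beta}(s) \le C(t-s) + C$
for $s \le t$.
\end{enumerate}
The bijection preserves the dimension of the span of each subset.
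\end{Lem}

\begin{proof}
Fix $n$, and write $\Sigma_t := \{ \beta \ge t \}$ as $\Pi(m)$.
Put $\Pi' := \Pi(c_g(n,m))$.
Since $m \ne e$, this polyhedron is contained in a half-space
$\Sigma' = \{ \beta' \ge t' \}$ with $\beta' \in \Phi'$.
Since $g$ is bijective, $\Sigma' = \Pi(c_g(n,m_1))$ for some $m_1 \ne e$.
By (\ref{eq:polyhedra}), $\Sigma_t$ lies in a bounded neighborhood of $\Pi(m_1)$.
The only element of $\Phi$ bounded below on $\Sigma_t$ is $\beta$,
and hence $\Pi(m_1)$ is a translate of $\Sigma_t$.
It follows that $\Hd(\Sigma', \Pi') < \infty$.
By the same reasoning, $\Pi'$ is a translate of $\Sigma'$,
which we write as $\{ \beta' \ge \tau_{n,\beta}(t) \}$.

Two half-spaces are at finite Hausdorff distance if and only if they are translates
of each other.
Hence $\beta'$ is independent of $t$, and $\beta \mapsto \beta'$ is injective.
The same argument for a quasi-inverse of $h_n$ shows that it is bijective.
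By comparing the inclusions and the Hausdorff distances among the $\Sigma_t$
with those among their images, we obtain (2).
Let $t = \beta(a)$.
Then (\ref{eq:polyhedra}) gives $\beta'(h_n(a)) \ge \tau_{n,\beta}(t) - C$.
For a large constant $C_1$, the point $a - C_1 H_0$ is far from $\Sigma_t$,
so that its image is not in $\Pi'$.
This gives the opposite estimate, and proves (1).

We show that the bijection does not depend on $n$. Fix $\beta' \in \Phi'$.
For each $\beta \in \Phi$, consider the closed set of those $n$ for which
$\beta' \circ h_n$ oscillates by at most $C$ on every level set of $\beta$.
For large $C$, these finitely many sets cover $N$.
They are disjoint, because $\beta' \circ h_n$ is unbounded and
$\ker \beta_1 + \ker \beta_2 = \LA$ for $\beta_1 \ne \beta_2$.
Since $N$ is connected, only one of them is nonempty.

Finally, let $\Psi \subset \Phi$.
By (1) and (2), $h_e$ maps $\bigcap_{\beta \in \Psi} \ker \beta$ within finite
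Hausdorff distance of $\bigcap_{\beta \in \Psi} \ker \beta'$.
These subspaces are thus quasi-isometric, and have the same dimension.
\end{proof}

A minimal linearly dependent subset of $\Phi$ is called a \textit{circuit}.
It has at least three elements.
Let $\Phi_1, \ldots, \Phi_k$ be the classes of the equivalence relation generated by
belonging to a common circuit.
Every linear relation in $\Phi$ is a sum of relations supported on circuits.
Hence the spans of the $\Phi_i$ form a direct sum.
We can choose a decomposition $\LA = \LA_0 + \LA_1 + \cdots + \LA_k$
so that $\Phi_i$ spans $\LA_i^\ast$ and vanishes on the other summands.
Let $\LN_i$ be the sum of the root spaces whose roots are multiples of
elements of $\Phi_i$.
A sum of two roots from different classes is not a root.
Together with (I2), this gives a decomposition into ideals,
\begin{equation}
\label{eq:product}
\LS = \LA_0 \oplus \LS_1 \oplus \cdots \oplus \LS_k, \qquad \LS_i := \LA_i + \LN_i .
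\end{equation}
By Lemma \ref{lem:walls}, $\LS'$ has a corresponding decomposition with
$\dim \LA'_i = \dim \LA_i$ for $0 \le i \le k$.

An element $m \in N$ belongs to $N_i$ if and only if no element of
$\Phi \setminus \Phi_i$ is bounded below on $\Pi(m)$.
By (\ref{eq:polyhedra}) and Lemma \ref{lem:walls},
this holds if and only if $c_g(n,m) \in N'_i$.
Therefore $g_i := c_g(e,\cdot\,)|_{N_i}$ is a homeomorphism $N_i \to N'_i$,
and $c_{g_i} = c_g$ on $N_i \times N_i$.

\begin{Lem}
\label{lem:factor}
The Lie algebras $\LS_i$ and $\LS'_i$ are isomorphic for $1 \le i \le k$.
\end{Lem}

\begin{proof}
First, assume that $\Phi_i = \{ \beta \}$, so that $\dim \LA_i = 1$.
Take $H \in \LA_i$ and $H' \in \LA'_i$ with $\beta(H) = \beta'(H') = 1$,
and consider the dilation groups $(N_i, \ad_H)$ and $(N'_i, \ad_{H'})$.
For $e \ne m \in N_i$, one has $\Pi(m) = \{ \beta \ge \log |m| + O(1) \}$,
and similarly in $N'_i$.
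Hence (\ref{eq:polyhedra}) and Lemma \ref{lem:walls} give
\[
\log |c_{g_i}(n,m)| = \tau_{n,\beta}(\log |m|) + O(1) .
\]
By Lemma \ref{lem:walls} (2), $g_i$ is quasisymmetric.
The assertion follows from Theorem \ref{thm:qs}.

Next, assume that $\Phi_i$ has more than one element.
Each $\beta \in \Phi_i$ belongs to a circuit.
Thus $\beta = \sum_{j=1}^l b_j \beta_j$ with $l \ge 2$, linearly independent $\beta_j$,
and $b_j \ne 0$.
Correspondingly, $\beta' = \sum b'_j \beta'_j$.
Lemma \ref{lem:walls} (1) yields
\[
\tau_{n,\beta} \Big( \sum b_j t_j \Big) = \sum b'_j \, \tau_{n,\beta_j}(t_j) + O(1)
\qquad (t_1, \ldots, t_l \in \R) .
\]
By varying only $t_1$ and $t_2$, we see that $\tau := \tau_{n,\beta}$ satisfies
\[
\tau(s+t) - \tau(s) - \tau(t) + \tau(0) = O(1) .
\]
Hence $\lim_{j \to \infty} 2^{-j} \tau(2^j t)$ is additive in $t$ and differs from
$\tau(t) - \tau(0)$ by $O(1)$.
By Lemma \ref{lem:walls} (2), it is linear with a positive slope. We thus have
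\[
\tau_{n,\beta}(t) = \kappa_{n,\beta} \, t + \tau_{n,\beta}(0) + O(1), \qquad
\kappa_{n,\beta} > 0 .
\]
For all $t$ large enough in terms of $n$, one has $d(n e^{tH_0}, e^{tH_0}) \le 1$,
and so $\tau_{n,\beta}(t) = \tau_{e,\beta}(t) + O(1)$.
Hence $\kappa_\beta := \kappa_{n,\beta}$ is independent of $n$,
and $\tau_{n,\beta}(0) = O(1)$. We conclude that
\[
\beta'(h_n(a)) = \kappa_\beta \, \beta(a) + O(1) \qquad (\beta \in \Phi_i) .
\]
It follows that there is a linear isomorphism $L : \LA_i \to \LA'_i$ with
$\beta' \circ L = \kappa_\beta \beta$ for $\beta \in \Phi_i$,
and that the $\LA'_i$-component of $h_n(a)$ is $La + O(1)$ for $a \in \LA_i$.

Consider the linear forms $\alpha$ and $\gamma \circ L$ on $\LA_i$,
where $\alpha$ and $\gamma$ run over the roots of $\LS_i$ and $\LS'_i$.
Choose $H \in \LA_i$ at which they are all positive,
and at which distinct forms take distinct values.
Then $(N_i, \ad_H)$ and $(N'_i, \ad_{LH})$ are dilation groups.
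Lemma \ref{lem:key} with $a = tH$ shows that $e^{-t}|m|$ and
$e^{-t} |c_{g_i}(n,m)|$ are bounded in terms of each other,
for $n, m \in N_i$ and $t \in \R$.
Thus $g_i$ is bi-Lipschitz.
By Theorem \ref{thm:bilip}, there is an isomorphism $\varphi : \LN_i \to \LN'_i$ with
$\varphi \circ \ad_H = \ad_{LH} \circ \varphi$.
By the choice of $H$, it maps each $\LN_\alpha$ onto a root space $\LN'_\gamma$ with
$\alpha = \gamma \circ L$, and there
$\varphi \circ U_\alpha = U'_\gamma \circ \varphi$.
By (I2), $L \oplus \varphi : \LS_i \to \LS'_i$ is a Lie algebra isomorphism.
\end{proof}

We are now in a position to state the main theorem.

\begin{Thm}
\label{thm:main}
Let $S$ and $S'$ be simply-connected completely solvable Lie groups,
and assume that $S'$ is of generalized Iwasawa-type.
Then $S$ and $S'$ are quasi-isometric if and only if they are isomorphic.
\end{Thm}

\begin{proof}
Isomorphic groups are quasi-isometric, since any two left-invariant metrics
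on a Lie group are bi-Lipschitz equivalent.
Conversely, assume that $S$ and $S'$ are quasi-isometric.
Proposition \ref{prop:structure} and Lemma \ref{lem:I2} show that $S$ is of
generalized Iwasawa-type.
In the decompositions (\ref{eq:product}), the abelian ideals $\LA_0$ and $\LA'_0$
have the same dimension, and the other ideals are isomorphic in pairs by
Lemma \ref{lem:factor}. Hence $\LS \cong \LS'$.
\end{proof}

\section{Einstein manifolds and Hadamard manifolds}
\label{sec:appl}

In this section, we apply the main theorem to homogeneous Riemannian manifolds,
which are assumed to be connected.

\begin{Thm}
\label{thm:einstein}
Let $M$ be a homogeneous Einstein manifold of negative scalar curvature.
\begin{enumerate}
\item
Every homogeneous Einstein manifold of negative scalar curvature which is
quasi-isometric to $M$ is isometric to $M$ up to scaling.
\item
Every simply-connected completely solvable Lie group which is quasi-isometric to $M$
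has a left-invariant metric isometric to that of $M$.
\end{enumerate}
\end{Thm}

\begin{proof}
By \cite{BL1} and \cite{BL2}, $M$ is isometric to an Einstein solvmanifold.
By \cite{L}, it is standard, that is, $[\LS,\LS]^\perp$ is abelian.
By \cite{H}, a standard Einstein solvmanifold of negative scalar curvature
is isometric to a group of Iwasawa-type with a left-invariant metric.
Thus Theorem \ref{thm:main} gives (2).
It also shows that the two manifolds in (1) are given by left-invariant
Einstein metrics on the same solvable group.
Such a metric is unique up to isometry and scaling, again by \cite{H} and \cite{L}.
\end{proof}

For example, the solvmanifolds attached to parabolic subalgebras in \cite{T}
all have the Einstein constant $-1/4$.
Two of them are therefore quasi-isometric only if they are isometric.

\medskip

Finally, let $M$ be a simply-connected homogeneous manifold of
nonpositive sectional curvature.
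Write $M = \R^l \times M_1$, where $M_1$ has no Euclidean de Rham factor.
By Azencott and Wilson (\cite{AW}), $M_1$ is isometric to a solvable Lie group $S_1$
with the following properties:
the orthogonal complement $\LA$ of $\LN := [\LS_1, \LS_1]$ is abelian,
and there is $H_0 \in \LA$ such that all eigenvalues of $\ad_{H_0}|_{\LN}$
have positive real parts.
For $H \in \LA$, let $\theta(H)$ be the semisimple part with imaginary eigenvalues
in the real Jordan decomposition of $\ad_H|_{\LN}$.
These are commuting derivations which depend linearly on $H$.
Let $S_0 = N \rtimes A$ be the completely solvable group in which $H$ acts by
$\ad_H - \theta(H)$.
We call $S_M := \R^l \times S_0$ the \textit{real shadow} of $M$.

\begin{Thm}
\label{thm:hadamard}
Up to isomorphism, $S_M$ is the only simply-connected completely solvable Lie group
quasi-isometric to $M$.
Hence two simply-connected homogeneous manifolds of nonpositive curvature are
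quasi-isometric if and only if their real shadows are isomorphic.
In particular, quasi-isometric purely real Heintze groups are isomorphic.
\end{Thm}

\begin{proof}
The closure $K$ of $\exp \theta(\LA)$ is a compact torus of automorphisms of $S_1$.
Both $S_1$ and $S_0$ are closed cocompact subgroups of $S_1 \rtimes K$.
Hence $M$ is quasi-isometric to $S_M$.

By Theorem \ref{thm:main}, it remains to check that $S_0$ is of
generalized Iwasawa-type. The condition (I1) is clear.
Let $Y$ be in a root space $\LN_\alpha$ of $S_0$.
The subgroup $A$ is flat and totally geodesic in $S_1$,
and the Killing field defined by $Y$ has length $\| \exp(-\ad_H) Y \|$ at $e^H$.
Since the curvature is nonpositive, this is a convex function of $H \in \LA$.
It tends to zero along every ray on which $\alpha$ increases,
and hence is nonincreasing along these rays.
By continuity, it is constant in the directions of $\ker \alpha$.
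Thus, for $H \in \ker \alpha$, the operator $\ad_H$ is skew-symmetric on $\LN_\alpha$,
and coincides with $\theta(H)$ there.
This proves (I2) for $S_0$.
The last assertion is the case $\dim \LA' = 1$ of Theorem \ref{thm:main}.
\end{proof}

\end{document}
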